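\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Infinite time front formation for the SQG equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a solution of the unforced inviscid surface quasi-geostrophic equation on the torus that stays smooth for all positive times and whose gradient grows like $t^{1/4}$. It converges to a steady state that is only $C^{5/6}$ across a front.
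\end{abstract}

\maketitle

\section{Introduction}

The surface quasi-geostrophic (SQG) equation
\begin{equation}\label{sqg}
\pa_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-1/2}\theta,
\end{equation}
governs the temperature on the boundary of a rapidly rotating stratified fluid \cite{Held}. Constantin, Majda and Tabak \cite{CMT} studied it as a model for the formation of sharp fronts and as an analog of the 3D Euler equation, with $\nabla^\perp\theta$ in the role of vorticity. Much of the later work asks whether this quantity can become unbounded when the data are smooth. Some natural scenarios of finite time blow up were excluded in \cite{Cord,CF}. Singularities have been constructed for modified SQG equations in the half-plane \cite{KRYZ,Zla2}, and for more singular models with an external force \cite{CDLM}.

For the 2D Euler equation, where global regularity comes for free, growth in infinite time is well documented \cite{Den,KS,Zla,CZ}. For \eqref{sqg}, Kiselev and Nazarov \cite{KN} obtained arbitrarily large growth of Sobolev norms over a finite time. He and Kiselev \cite{HK} drew attention to the lack of smooth solutions whose derivatives grow for infinite time. They found data for which either $\nabla^2\theta$ grows exponentially or the solution blows up, but their argument does not tell which of the two happens. On the other hand, the regular global solutions of finite energy known to us are steady, rotate or travel \cite{CCG,GS,ADDMW}, or converge in a high Sobolev norm to a smooth steady state \cite{CFMS}. Their gradients are bounded. Growth and global regularity are hard to combine, because the thin filaments that usually carry large gradients are strongly unstable \cite{Held}. Inviscid damping is not expected to help either; see the discussion in \cite{CFMS}.

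We show that the two can be combined.

\begin{theorem}\label{main}
There is a solution $\theta\in C^\infty(\T^2\times[0,\infty))$ of \eqref{sqg} such that, for all $t\ge1$,
\begin{equation}\label{rate}
c\,t^{1/4}\le\|\nabla\theta(\cdot,t)\|_{L^\infty}\le C\,t^{1/4},\qquad
\|\nabla^k\theta(\cdot,t)\|_{L^\infty}\ge c_k\,t^{(6k-5)/4}\quad(k\ge2),
\end{equation}
with positive constants $c,C,c_k$. As $t\to\infty$, the solution converges uniformly to a steady weak solution that belongs to $C^{5/6}(\T^2)$ and to no better H\"older class.
\end{theorem}

\noindent\textit{Remark.} To our knowledge, this is the first global smooth solution of \eqref{sqg} with finite energy whose derivatives are shown to be unbounded. The rate is slower than the conditional rate in \cite{HK}, but there is no blow up alternative, and the first derivative already grows. By the scaling $\lambda\theta(x,\lambda t)$, the data can be made small in any given $C^k$ norm. The solution is special, and we claim nothing about nearby data.

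\smallskip
The scenario involves no filaments. At each time the solution is close to a steady state, and this steady state changes slowly. On one closed streamline, the minimal speed $\ep$ tends to zero, and in the limit a cusp-shaped stagnation point appears there. The period of the streamline is of order $\ep^{-1/4}$. The area between two level curves of $\theta$ is conserved, and more and more of it is stored near the slow point. Everywhere else the curves are pressed together, by a factor equal to the period. The slow change is produced by a pair of small vortices that approach a degenerate equilibrium, which gives $\ep\sim1/t$.

In Section~\ref{back} we build the steady flow that carries these vortices. In Section~\ref{key} we add the front and estimate the steady states uniformly in $\ep$. In Section~\ref{con} we find a solution up to an error $O(t^{-\infty})$ and then remove the error.

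Several of the tools are borrowed. Steady Euler flows were parametrized by their distribution functions in \cite{CS}, and their adiabatic evolution in slowly deforming domains was studied in \cite{VW}. Concentrated SQG vortices were constructed in \cite{ADDMW}. The quadratic form that we use is Arnold's \cite{AK}. Lemma~\ref{adia} is a version of the adiabatic theorems in \cite{BN,Nen}. Solving backward from infinity is familiar from the theory of multi-solitons \cite{Mar}.

\section{The background flow}\label{back}

We work on $\T_M=(\R/2\pi\Z)\times(\R/2\pi M\Z)$, where $M$ is a large integer. If $\theta$ solves \eqref{sqg} there, then $\theta(Mx,Mt)$ solves it on $\T^2$. Temperatures, stream functions and their perturbations will be even, $f(-x)=f(x)$. The word \emph{parity} refers to the reflection $x_1\mapsto-x_1$, which is a symmetry of some of our steady states. We write $\{f,g\}=\nabla^\perp f\cdot\nabla g$, where $\nabla^\perp=(-\pa_2,\pa_1)$, and $K=(-\Delta)^{-1/2}$. The kernel of $K$ is smooth except at the origin, where it differs from $1/(2\pi|x|)$ by a smooth function.

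A \emph{band} is a horizontal strip or a circular ring $U$, with coordinates $(\alpha,\beta)$ such that $\alpha\in\R/2\pi\Z$ and $dx=d\alpha\,d\beta$, together with a smooth nondecreasing \emph{profile} $G$. For $\chi\in C^1(U)$ strictly increasing in $\beta$, put
\[ A(c)=|\{x\in U:\chi(x)<c\}|,\qquad s=A(\chi). \]
We always require that the level sets with $s$ in a fixed neighborhood of $\supp G'$ be closed curves inside $U$, and we consider only these level sets. Fix a cutoff $\zeta(s)$ supported in that neighborhood and equal to one near $\supp G'$. Given a finite family of disjoint bands, symmetric under $x\mapsto-x$, let $R(\chi)$ be the continuous function that equals $G(s)$ plus a fixed constant on each band and is locally constant elsewhere.

On a level curve, $d\tau=d\alpha/\pa_\beta\chi$ is the travel time of the flow $\nabla^\perp\chi$. Set
\[ P(c)=A'(c)=\oint d\tau,\qquad \Pi f=f-\frac1P\oint f\,d\tau,\qquad W=G'(s)P(\chi)\ge0, \]
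with $W=0$ off the bands. Let $Hf$ be $\zeta(s)$ times the solution $h$ of $\{\chi,h\}=\Pi f$ that vanishes at $\alpha=\pi$. The variation of $s$ in the direction $f$ is $P\Pi f$. Therefore
\begin{equation}\label{dR}
\nabla R(\chi)=W\nabla\chi,\qquad R'(\chi)f=W\Pi f=\{R(\chi),Hf\}.
\end{equation}
For the same reason, if $\chi$ depends on time, then
\begin{equation}\label{transp}
\pa_ts+\{\chi+H\pa_t\chi,s\}=0\quad\text{where }\zeta=1.
\end{equation}
So $\theta=R(\chi)$ solves \eqref{sqg} provided that $K\theta=\chi+H\pa_t\chi$.

We begin with a constrained steady problem. Given smooth $m=(m_1,m_2)$, an external potential $\phi$ that is smooth on the bands, and $q\in\R^2$, we look for $\chi$ and $\nu\in\R^2$ such that
\begin{equation}\label{steady}
\chi=KR(\chi)+\phi-\nu\cdot m,\qquad \int mR(\chi)\,dx=q.
\end{equation}
The linearized problem is
\begin{equation}\label{lin}
f-KW\Pi f+\mu\cdot m=g,\qquad \int mW\Pi f\,dx=e.
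\end{equation}
Call a solution of \eqref{steady} \emph{stable} if $\pa_\beta\chi>0$ on the bands, $W\Pi m_1$ and $W\Pi m_2$ are linearly independent, and
\begin{equation}\label{Q}
Q(w):=\int\frac{w^2}W-\int wKw\ \ge\ c\int\frac{w^2}W\qquad\text{for all }w=W\Pi f\text{ with }\int mw=0.
\end{equation}
In terms of $W^{-1/2}w\in L^2$, the form $Q$ is given by $1-\Pi W^{1/2}KW^{1/2}\Pi$. Since $K$ is compact, this operator depends on $\chi\in C^1$ continuously in norm. Hence stability is an open condition.

\begin{lemma}\label{ift}
At a smooth stable solution, \eqref{lin} is uniquely solvable. Whenever this is so and $\pa_\beta\chi>0$, the problem \eqref{steady} has a locally unique solution that depends smoothly on $q$, $\phi$ and the profiles. If $\phi=0$, then $\nu=\nabla E$, where $E(q)=\frac12\int\theta K\theta$ and $\theta=R(\chi)$. Moreover,
\begin{equation}\label{third}
(e\cdot\pa_q)^3E=\sum_U\int\Big(G''(A)B_1^3+G'(A)\big(3B_1B_2'-PB_3'\big)\Big)\,dc.
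\end{equation}
Here $B_j(c)=\oint f^j\,d\tau$, and $f$ is $e\cdot\pa_q\chi$ minus an arbitrary constant on each band.
\end{lemma}

\begin{proof}
The problem \eqref{lin} is Fredholm of index zero. If $g=0$ and $e=0$, then $w=W\Pi f$ satisfies $Q(w)=0$. So $w=0$, $f=-\mu\cdot m$, and then $\mu=0$. The map $R$ is built from composition and inversion of functions, so it is $C^j$ from $H^{k+j}$ to $H^k$ on the bands, $k\ge2$. Since $K$ gains a derivative, the implicit function theorem applies in $H^3$. Differentiating the equation gives all higher regularity.

Let a dot denote $e\cdot\pa_q$, and let $f=\dot\chi$. Then $\dot E=\int(\chi+\nu\cdot m)W\Pi f=\nu\cdot e$. We also have
\[ f=K\dot\theta-\dot\nu\cdot m,\qquad \ddot\chi=K\ddot\theta-\ddot\nu\cdot m,\qquad \ddot\theta=W\Pi\ddot\chi+R''(f,f),\qquad\int m\ddot\theta=0. \]
Pairing the second identity with $\dot\theta=W\Pi f$ gives $\ddot\nu\cdot e=\int fR''(f,f)$. This is the variation, in the direction $f$, of
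\[ \int fW\Pi f\,dx=\sum_U\int G'(A)(PB_2-B_1^2)\,dc. \]
It does not change if we subtract constants from $f$. The variations of $A$, $P$, $B_j$ are $-B_1$, $-B_1'$, $-B_{j+1}'$, and one integration by parts yields \eqref{third}.
\end{proof}

\begin{proposition}\label{bg}
There are $M$, $m$ and a family of bands, with profiles depending smoothly on $\lambda\in\R^5$, such that \eqref{steady} with $\phi=0$ has a smooth stable solution $\chi_*$ at $q=0$, $\lambda=0$. The bands and $\chi_*$ respect parity, $m_1$ is odd in $x_1$, and $m_2$ is even in $x_1$. The nearby solutions have the following properties.
\begin{enumerate}
\item[(a)] There is a point $p=(0,y_p)$ such that the strip $U_0=\{|x_2-y_p|\le1\}$ misses the bands and $\supp m$. We have $\pa_2\chi_*\asymp|x-p|^2$ on $U_0$ and $\pa_1^2\chi_*(p)<0$. The level set of $\chi_*|_{U_0}$ through $p$ is a closed curve inside $U_0$.
\item[(b)] At $q=0$, $\big(\pa_2\chi(p),\pa_2^2\chi(p),\nu_2,\pa_{q_1}\nu_1,\pa_{q_2}\nu_2\big)=\lambda$.
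\item[(c)] At $\lambda=0$, $\nu=\nabla E_3+O(|q|^3)$, where $E_3=q_2(e_1q_1^2-e_2q_2^2)$ and $e_1e_2>0$.
\item[(d)] At $q=0$, $\lambda=0$, both $\pa_{q_2}\pa_2\chi(p)$ and $\Omega_*=\int\pa_{q_1}\theta\,H\pa_{q_2}\chi\,dx$ are nonzero.
\end{enumerate}
\end{proposition}

\begin{proof}
The flow consists of a shear and three small vortices.

\emph{Step 1: the shear.} Let $\rho_1,\dots,\rho_6\ge0$ be narrow smooth bumps of unit mass, centered at distinct points of $(0,\pi)$. Let $S(y)$ be even and $2\pi$-periodic, with $S'=\sum d_i\rho_i$ on $(0,\pi)$. Its stream function $\Psi$ satisfies
\[ \Psi'(y)=\frac1\pi\int_0^\pi\log\left|\frac{\tan(y'/2)+\tan(y/2)}{\tan(y'/2)-\tan(y/2)}\right|S'(y')\,dy'. \]
For small $y$ this equals $\tan(y/2)F(\tan^2(y/2))$, where
\[ F(\xi)=\frac2\pi\sum_{j\ge0}\frac{\xi^j}{2j+1}\sum_id_i\int\rho_i\cot^{2j+1}(y'/2)\,dy'. \]
In the limit of zero width, the first six Taylor coefficients are obtained from $d$ by a Vandermonde matrix, up to diagonal factors. So we can arrange that $F=\xi^5+O(\xi^6)$, with all $|d_i|$ bounded above and below independently of the width. We fix the width so small that the logarithmic singularity gives $\Psi'$ the sign of $d_i$ near $\supp\rho_i$.

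The shear on $\T_M$ is $S(x_2/M)$, with stream function $\psi_s=M\Psi(x_2/M)$. It has the form $R(\psi_s)$ for twelve strips, with $\beta=\pm x_2$ and $W=O(1/M)$. Here $\Pi$ removes the mean in $x_1$, so the inequality in \eqref{Q} holds for large $M$, without any constraint.

Let $1<y_z<y_p-2$ be given. Divided differences of $F$ at nodes near zero are close to its Taylor coefficients. Hence, for large $M$, a small change of $d$ gives $F$ a triple zero at $\tan^2(y_z/2M)$ and a double zero at $\tan^2(y_p/2M)$. Then $\psi_s'\asymp(x_2-y_p)^2$ on $U_0$. For the same reason, the values of $\psi_s',\psi_s'',\psi_s'''$ at $y_z$ and $y_p$ are linear coordinates on the space of vectors $d$.

\emph{Step 2: one vortex in $\R^2$.} Let $\Theta\in C_c^\infty(\R^2)$ be radial, nonincreasing, constant near zero and of unit mass. On the $n$th angular mode, convolution with $1/(2\pi|x|)$ has a kernel $K_n(r,r')$, and $K_1>K_2>\dots>0$. Indeed, $1/|x|$ is a superposition of Gaussians, and the Fourier coefficients of $e^{c\cos\alpha}$, $c>0$, are positive and decreasing. The stream function $\psi_v$ of $\Theta$ satisfies $\psi_v'=K_1\Theta'<0$. So $\Theta=R(\psi_v)$ for a ring with $\beta=-r^2/2$, and $W=\Theta'/\psi_v'$.

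The function $W^{1/2}|\psi_v'|$ is a positive eigenfunction of $W^{1/2}K_1W^{1/2}$ with eigenvalue one. By the Perron--Frobenius theorem this is the top eigenvalue, it is simple, and $\sup_{n\ge2}\|W^{1/2}K_nW^{1/2}\|<1$. Thus $Q\ge0$, its kernel is spanned by $\pa_1\Theta$ and $\pa_2\Theta$, and it is coercive when $\int xw=0$. In particular it is coercive on even $w$.

\emph{Step 3: gluing.} Let $z$ be near $z_0=(0,y_z)$, and let $\Gamma>0$. Near $z_0$, let $m$ be $x-z_0$ times a radial cutoff, and extend it evenly. We look for a solution close to
\[ S(x_2/M)+\kappa^{-1}\Big[\Theta\Big(\frac{x-z}\kappa\Big)+\Theta\Big(\frac{x+z}\kappa\Big)-\Gamma\,\Theta\Big(\frac x\kappa\Big)\Big] \]
and with the same profiles. The vortex $\theta_z$ near $z_0$ is required to have center of mass $z$, which means that $q=2\kappa(z-z_0)$. Rescale each ring to unit size, and take $\kappa\nu$ as an unknown. The equations on the bands then depend smoothly on $\kappa$ down to $\kappa=0$. There they decouple, up to additive constants, into the problems of Steps 1 and 2. As in Lemma~\ref{ift}, we obtain solutions that are smooth in $(\kappa,z,d,\Gamma)$. They are stable for small $\kappa$, because $\int W=O(\kappa)$ on each ring, so that the terms of $Q$ coupling a ring to other bands are $O(\kappa^{1/2})$.

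Let $g(x,x')$ be the kernel of $(1-KW\Pi)^{-1}K$ for the shear. On $U_0$, up to a constant,
\[ \chi=\psi_s+\kappa f+O(\kappa^2),\qquad f(x)=g(x,z)+g(x,-z)-\Gamma g(x,0). \]
Since $\int\theta_z\nabla\chi=\int\theta_z\nabla K\theta_z=0$, the multiplier $\nu$ is the average of $\nabla K(\theta-\theta_z)$ with weight $\theta_z$. So it is smooth down to $\kappa=0$, and
\[ \nu=\nabla\psi_s(z)+\kappa\nabla_x\big[(g-K)(x,z)+g(x,-z)-\Gamma g(x,0)\big]_{x=z}+O(\kappa^2). \]
On the ring around $z$, we have $\pa_{z_j}\theta=-\pa_j\theta$ up to a relative error $O(\kappa)$. Also $-\pa_2\theta=\{\theta,x_1\}$. Each of the two moving rings therefore contributes $\kappa+O(\kappa^2)$ to $\int\pa_{z_1}\theta\,H\pa_{z_2}\chi$. The other bands contribute $O(\kappa^2)$. Hence $\Omega_*\ne0$.

\emph{Step 4: the parameters.} The nonzero $x_1$-modes of $K$ decay exponentially in $x_2$, and the strips are at distance of order $M$. So, as $M\to\infty$, we have $g-K\to0$ locally with all derivatives. Up to a constant, the kernel of $K$ converges to $-(2\pi^2)^{-1}\log|x_2|+k(x)$, where
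\[ k(x)=\sum_{n\ge1}\cK(n|x_2|)\cos nx_1,\qquad\cK(y)=\frac1{\pi^2}\int_0^\infty e^{-y\cosh v}\,dv. \]
Note that $\cK'/\cK\to-1$ at infinity. The conditions in the next paragraph persist under small perturbations, so we check them in the limit $\kappa=0$, $M=\infty$.

We have $\kappa^{-1}\pa_{z_1}\nu_1=2(\pa_1^2k)(2z)-\Gamma\pa_1^2k(z)$. For large $y_z$, this expression at $z=z_0$ has a simple zero $\Gamma\in(0,1)$. Its $z_2$ derivative there is $2(\pa_1^2k)(2z_0)(-2+1+o(1))\neq0$. Fix $y_z$ and take $y_p$ much larger. On $U_0$ the first harmonic of $f$ dominates the higher ones. Its coefficient $\cK(x_2-y_z)+\cK(x_2+y_z)-\Gamma\cK(x_2)$ is positive and decreasing. Therefore
\begin{equation}\label{fsign}
\pa_1^2f(p)<0,\qquad\pa_2f(x)-\pa_2f(0,x_2)\asymp x_1^2\quad(|x_1|\le\pi).
\end{equation}
Up to an exponentially small error, $\pa_{z_2}\pa_2f(p)$ equals $(2\pi^2)^{-1}((y_p+y_z)^{-2}-(y_p-y_z)^{-2})$, so it is nonzero. Fix $y_p$, and then $M$.

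At $z=z_0$, consider the seven quantities
\[ \pa_2\chi(p),\quad\pa_2^2\chi(p),\quad\nu_2,\quad\kappa^{-1}\pa_{z_1}\nu_1,\quad\pa_{z_2}\nu_2,\quad\pa_2^3\chi(p),\quad\pa_{z_2}^2\nu_2. \]
Their Jacobian with respect to $(d,\Gamma)$ is invertible at $\kappa=0$. For small $\kappa$ we make the first five vanish and keep the sixth at its value for $\kappa=0$. We set the last one equal to $\pm\kappa$, with sign opposite to that of $\pa_{z_1}^2\nu_2=\pa_{z_1}\pa_{z_2}\nu_1$. By parity, this gives (c). Property (d) has been checked. Property (a) follows from \eqref{fsign}, parity and $\psi_s'\asymp(x_2-y_p)^2$; the level curve through $p$ lies within $O(\kappa^{1/3})$ of $x_2=y_p$. Finally, fix $\kappa$ and let the first five quantities vary. This gives (b).
\end{proof}

\section{Key estimates}\label{key}

The background is now fixed, and all constants may depend on it. We add the bands $\pm U_0$, with $(\alpha,\beta)=(x_1,x_2)$ on $U_0$ and profile $aG_0$. Here $G_0'\ge0$ is supported near the value of $s$ on the level curve of $\chi_*$ through $p$, and is positive at this value. We denote by $R_0$ and $W_0$ the contributions of the new bands to $R$ and $W$. The amplitude $a>0$ and the number $\ep_0$ below will be small, and $o(1)$ denotes a quantity that is small when both of them are.

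The half-plane $q_2\,\pa_{q_2}\pa_2\chi(p)>0$ contains two rays on which $E_3=0$. The field $\Omega_*^{-1}\nabla^\perp E_3$ is tangent to both, and points toward the origin on one of them. Let $\cS$ be the part $0<|q|\le\ep_0$ of a narrow closed sector around this ray. In $\cS$ the radial component of the field is at most $-c|q|^2$, and on the two sides the field points strictly outward. For the background solutions we have
\begin{equation}\label{unfold}
q\cdot\pa_q\pa_2\chi(p)\big|_{q=0}\asymp|q|\qquad(q\in\cS).
\end{equation}

From now on we write $x$ for $x-p$ on $U_0$, and we use the notation
\[ r=\tfrac92,\qquad\sigma=1-\tfrac2r=\tfrac59,\qquad\delta=\ep^{3/2},\qquad\varrho=\big(\sin^4(x_1/2)+x_2^6+\ep^3\big)^{1/12}. \]
It matters that $\sigma>1/2$. For $\ep\ge0$, let $\cC_\ep$ consist of the functions with $\|\chi-\chi_*\|_{C^{1,\sigma}(U_0)}\le c_0$ and
\begin{equation}\label{class}
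\begin{gathered}
C_0^{-1}(\ep+|x|^2)\le\pa_2\chi\le C_0(\ep+|x|^2),\\
|\pa_1\chi-\pa_1\chi_*|\le c_0\big(|x_1|+|x_2|^{3/2}+\ep^{3/4}\big).
\end{gathered}
\end{equation}
The constants $c_0$ (small) and $C_0$ (large) are fixed before $a$. A convex combination of elements of $\cC_\ep$ and $\cC_{\ep'}$ lies in the class whose index is the same combination of $\ep$ and $\ep'$.

The first lemma is the source of the growth.

\begin{lemma}\label{period}
Let $\chi\in\cC_\ep$, and measure the levels $c$ from $\chi(0)$. Then
\begin{equation}\label{P}
|\pa_1\chi|+\varrho^{-1}\pa_2\chi\asymp\varrho^3,\qquad P(c)\asymp(|c|+\delta)^{-1/6}.
\end{equation}
In particular, $P(\chi)$ is bounded in every Lebesgue space with exponent less than $5$. These bounds remain true if $\chi$ is only $C^1$ close to $\chi_*$ and satisfies \eqref{class} with doubled constants. If $\chi\in\cC_\ep$, $\|f\|_{C^\sigma}\le1$ and $B(c)=\oint(f-f(0))\,d\tau$, then for some $\gamma_0>0$,
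\begin{equation}\label{flux}
|\Pi f|\lesssim\varrho,\qquad|Hf|+|B|\lesssim1,\qquad|B(c)-B(0)|\lesssim|c|^{\gamma_0}.
\end{equation}
\end{lemma}

\begin{proof}
By parity, $\pa_1\chi_*=x_1(\pa_1^2\chi_*(0)+O(|x|))$. So $|\pa_1\chi|\lesssim\varrho^3$, $\pa_2\chi\lesssim\varrho^4$ and $|\chi-\chi(0)|\lesssim\varrho^6$. Consider a dyadic shell $\varrho\asymp\rho$. We have $\pa_2\chi\gtrsim\rho^4$ on it, except possibly in two boxes $\pm x_1\asymp\rho^3$, $|x_2|\ll\rho^2$, which occur when $\ep^{1/4}\ll\rho\ll1$. In these boxes $|\pa_1\chi|\gtrsim\rho^3$. This proves the first bound in \eqref{P}.

Use $d\tau=|dx_2/\pa_1\chi|$ in the boxes and $d\tau=dx_1/\pa_2\chi$ elsewhere. We find that a level curve spends time $O(1/\rho)$ in the shell. The curve of level $c$ lies in $\varrho\gtrsim\rho_c:=(|c|+\delta)^{1/6}$, so $P\lesssim1/\rho_c$.

If $\rho\ge\rho_c$ and $|x_1|\le\rho^3$, then $|\chi(x_1,0)-\chi(0)|\lesssim\rho^6$. By \eqref{class}, the corresponding arc of the curve lies in $|x_2|\lesssim\rho^2$. With $\rho=\rho_c$ this gives $P\gtrsim\rho_c^3/\rho_c^4$. The integrability of $P(\chi)$ follows from $\int P^n\,dx=\int P^{n+1}\,dc$.

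Since $|x|\lesssim\varrho^2$, the region $\varrho\lesssim\rho$ contributes $O(\rho^{2\sigma-1})$ to $\oint|f-f(0)|\,d\tau$. This bounds $B$ and $Hf$, and gives $|\Pi f|\lesssim|x|^\sigma+1/P\lesssim\varrho$.

Finally, let $\rho\ge|c|^{1/6}$. The arcs $|x_1|\le\rho^3$ contribute $O(\rho^{2\sigma-1})$ to $B(c)$ and $B(0)$. For $\rho\ge\ep^{1/4}$ this was just shown, and otherwise the contribution is at most $C\rho^3\ep^{\sigma/2-1}\le C\rho^{2\sigma-1}$. Off these arcs, $\pa_2\chi\gtrsim\rho^6$. There the two curves are $O(|c|\rho^{-6})$ apart, and the integrands differ by $O(|c|^\sigma\rho^{-18})$. It remains to take $\rho=|c|^{\sigma/19}$.
\end{proof}

Next we show that the field of the front is too weak to destroy the cusp.

\begin{lemma}\label{self}
Let $\chi\in\cC_\ep$ and $\phi=KR_0(\chi)$. Then $\|\phi\|_{C^{1,\sigma}}\lesssim a$, and there are affine functions $l_1,l_2$ with coefficients $O(a)$ such that
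\begin{equation}\label{taylor}
|\pa_1\phi-l_1|\lesssim a(\ep^{3/4}+|x|^{3/2}),\qquad|\pa_2\phi-l_2|\lesssim a(\ep+|x|^2).
\end{equation}
Moreover, the function $g=KW_0\Pi f$ satisfies
\begin{equation}\label{lip}
\|g\|_{W^{1,r}}\lesssim a\|f\|_{L^\infty},\qquad|g(x)-g(0)|\lesssim a|x|\,\|f\|_{C^\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\|W_0\|_{L^r}\lesssim a$, and $K$ maps $L^r$ to $W^{1,r}\subset C^\sigma$. Suppose that $|F(y)|\le W_0(y)|y|^k$ with $k\in\{\sigma,1,2\}$. Then $KF$ is a polynomial of degree less than $k+\sigma$, with coefficients $O(a)$, plus $O(a|x|^{k+\sigma})$. To see this, subtract from $K(x-y)$ its Taylor polynomial in $x$ of degree $\lfloor k+\sigma\rfloor$. Apply H\"older's inequality to the remainder for $|y|>2|x|$, and to each term separately for $|y|\le2|x|$.

Now $\pa_i\phi=K(W_0\pa_i\chi)$, with $|\pa_1\chi|\lesssim\ep^{3/4}+|x|$ and $|\pa_2\chi|\lesssim\ep+|x|^2$. This proves the claims about $\phi$. For the second bound in \eqref{lip}, write
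\[ W_0\Pi f=W_0(f-f(0))-aG_0'(s)B(\chi). \]
The first term is covered by the case $k=\sigma$, since $2\sigma>1$. By Lemma~\ref{period}, the second term is bounded and H\"older continuous at the origin. After we subtract its value there, $K$ maps it to a function that is Lipschitz at the origin.
\end{proof}

In the rest of the paper $\ep=|q|$.

\begin{proposition}\label{family}
There is $\lambda=O(a)$ such that \eqref{steady}, with $\phi=0$ and the enlarged family of bands, has solutions $(\chi^q,\nu(q))$ for $q\in\cS\cup\{0\}$, with $\chi^q|_{U_0}\in\cC_\ep$. They are smooth in $(x,q)$ for $q\ne0$. As $q\to0$, we have $\chi^q\to\chi^0$ in $C^1$, $\nu\to\nu(0)=0$ and $\pa_q\nu\to0$. The problem \eqref{lin} at $\chi^q$ is uniquely solvable, with
\begin{equation}\label{inv}
\|f-g\|_{W^{1,r}}+|\mu|\lesssim\|g\|_{L^\infty}+|e|.
\end{equation}
On the old bands, $\chi^q$ and $\pa_q\chi^q$ differ from their background values by $o(1)$ in each $C^k$.
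\end{proposition}

\begin{proof}
Given $\chi\in\cC_\ep$, let $(\tilde\chi,\nu)$ solve \eqref{steady} for the old bands, with $\phi=KR_0(\chi)$. Lemma~\ref{ift} applies, since on those bands $\phi$ is $O(a)$ in every $C^k$. On $U_0$ the function $\tilde\chi-\phi$ is smooth and depends smoothly on the data. We need $\tilde\chi=\chi$ on $U_0$.

Form $W\Pi$ from $\chi$ on the new bands and from $\tilde\chi$ on the old ones. By \eqref{lip}, $KW\Pi$ differs from its background value by $o(1)$ as an operator on $C^\sigma$. So \eqref{lin} is solvable, and solving it for $f-g$ gives \eqref{inv}. Let $D$ be the matrix $e\mapsto\mu$ for $g=0$. It is continuous under $C^1$ convergence of $\chi$, including the case $\ep\to0$. Indeed, $W\Pi:C^\sigma\to L^r$ is continuous in norm: we have uniform convergence away from the level $\chi(0)$, and $W$ is bounded in a space better than $L^r$.

\emph{The case $q=0$.} Let $\chi\in\cC_0$ be even in $x_1$, and let $|\lambda|\le C_1a$. By \eqref{taylor} and parity,
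\begin{align*}
\pa_2\tilde\chi&=\pa_2\chi_*+c_1+c_2x_2+O\big((a+|\lambda|)|x|^2\big),\\
\pa_1\tilde\chi&=\pa_1\chi_*+O\big((a+|\lambda|)(|x_1|+|x|^{3/2})\big).
\end{align*}
Also $\nu_1=0$, and $D$ is diagonal. By Proposition~\ref{bg}(b), the vector $\mathbf c=(c_1,c_2,\nu_2,D_{11},D_{22})$ equals $\lambda+O(a)$. For large $C_1$ and small $a$, the map
\[ (\chi,\lambda)\mapsto\big(\tilde\chi-c_1x_2-\tfrac12c_2x_2^2,\ \lambda-\mathbf c\big) \]
therefore sends our set of pairs into itself. This set is convex and compact in $C^1\times\R^5$. The map is continuous, since the remainder bounds above are uniform. Schauder's theorem gives a fixed point $(\chi^0,\lambda)$, and there $\mathbf c=0$. We keep this $\lambda$.

\emph{The case $q\in\cS$.} Let $\chi\in\cC_\ep$ satisfy $\|\chi-\chi^0\|_{C^\sigma}\le C_2\ep$, and put $\Delta=K(R_0(\chi)-R_0(\chi^0))$. Integrating \eqref{lip} along the segment from $\chi^0$ to $\chi$, we get
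\begin{equation}\label{Delta}
\|\Delta\|_{C^\sigma}\lesssim a\ep,\qquad|\Delta(x)-\Delta(0)|\lesssim a\ep|x|.
\end{equation}
The function $\Delta$ also satisfies \eqref{taylor}, with some affine $l_1,l_2$. Test $\pa_i\Delta$ against bumps of width $\sqrt\ep$, integrate by parts and use \eqref{Delta}. We find that $|l_1|\lesssim a\ep^{3/4}$ and $|l_2|\lesssim a\ep$ for $|x|\le\sqrt\ep$. Hence $\Delta$ satisfies \eqref{taylor} with $l_1=l_2=0$.

On $U_0$, the remaining part $\tilde\chi-\chi^0-\Delta$ equals the background derivative $q\cdot\pa_q\chi$, up to $o(1)\ep$ in $C^2$. Together with \eqref{unfold}, this shows that $\tilde\chi\in\cC_\ep$ and $\|\tilde\chi-\chi^0\|_{C^\sigma}\le C_2\ep$, provided $C_0$ and $C_2$ were chosen large. By \eqref{lip}, the map $\chi\mapsto\tilde\chi$ is a contraction in $L^\infty$, and its fixed point $\chi^q$ is Lipschitz in $q$.

For $q\ne0$ we have $\pa_2\chi^q>0$, so $R(\chi^q)$ is as regular as $\chi^q$. Bootstrapping and Lemma~\ref{ift} give smoothness. Then $\pa_q\nu=D$, which tends to zero by continuity. The last claim holds because $\phi$ and $\pa_q\phi$ are $O(a)$ in each $C^k$ on the old bands.
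\end{proof}

The front also leaves the motion of the vortices almost unchanged.

\begin{lemma}\label{cubic}
For $q\in\cS$ we have $\nu(q)=\nabla E_3(q)+o(1)|q|^2$.
\end{lemma}

\begin{proof}
Since $\nu$ and $\pa_q\nu$ vanish at the vertex, it suffices to show that $U_0$ contributes $O(a)$ to \eqref{third} when $|e|=1$. Normalize $f$ there by $f(0)=0$. By \eqref{inv} and \eqref{lip}, $\|f\|_{W^{1,r}}\lesssim1$ and $|f|\lesssim|x|$. By \eqref{flux}, $B_1$ is bounded. Also
\begin{equation}\label{BB}
\int\big(|B_2'|+P|B_3'|\big)\,dc\le\int\Big(\Big|\pa_2\frac{f^2}{\pa_2\chi}\Big|+P\Big|\pa_2\frac{f^3}{\pa_2\chi}\Big|\Big)\,dx.
\end{equation}

Let $\rho\ge\sqrt\ep$, and write $\pa_2\chi=g_1+g_2$ with $g_1=K(\mathbf 1_{|x|<4\rho}W_0\pa_2\chi)$. Then $\|g_1\|_{W^{1,r}}\lesssim\rho^2$. On $|x|<2\rho$, the function $g_2$ is $O(\rho^2)$, and its second derivatives are bounded because $\int W_0|y|^{-1}dy\lesssim1$. So $|\nabla g_2|\lesssim\rho$ on $|x|<\rho$, and $\|\pa_2^2\chi\|_{L^r(|x|<\rho)}\lesssim\rho^{1+2/r}$.

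On the shell $\sqrt\ep+|x|\asymp\rho$, the integrand in \eqref{BB} is at most
\[ C(\rho^{-1}+P)\big(|\pa_2f|+\rho^{-1}|\pa_2^2\chi|\big). \]
The last factor is bounded in $L^r$ on the shell. So the shell contributes $O(\rho^{1-2/r}+\rho^{2-4/r})$, and the sum over dyadic $\rho$ converges.
\end{proof}

It remains to estimate higher derivatives. On $\pm U_0$ define the lengths
\[ \ell_1=\delta\varrho^{-3},\qquad\ell_2=\delta/(\ep+|x|^2), \]
and extend them to be comparable to $\delta$ elsewhere. They are uniformly Lipschitz in $x$, and $\delta\lesssim\ell_1\lesssim\ell_2\lesssim\sqrt\ep$. Let $Z^n$ stand for any of the operators $\ell_1^i\ell_2^j\delta^{|k|}\pa_1^i\pa_2^j\pa_q^k$ of order $n$. We write $f\in S^\gamma$ if
\[ |Z^nf(x,q)|\le C_{n,\gamma'}\,\ep^{\gamma'}\qquad\text{for all }n\ge0,\ \gamma'<\gamma. \]
For a weight $w$, the notation $f\in wS^\gamma$ means the same with an extra factor $w$ on the right. On a box with sides proportional to $\ell_1,\ell_2,\delta,\delta$, these lengths and $\varrho$ are comparable to constants. Interpolation on such boxes gives the following principle:
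\begin{equation}\label{interp}
\text{if $f$ lies in some $S^{\gamma'}$ and }|f|\lesssim\varrho^j\ep^\gamma,\text{ then }f\in\varrho^jS^\gamma.
\end{equation}

\begin{lemma}\label{symb}
\begin{enumerate}
\item[(a)] $\pa_i\chi^q\in\ell_i^{-1}S^{3/2}$ and $\pa_q\chi^q\in S^0$.
\item[(b)] Let $\chi\in\chi^q+S^2$, and let $\ep$ be small. Then \eqref{P} holds and $P(\chi)\in PS^0$. The operators $\Pi$ and $KW\Pi$ preserve $S^\gamma$, and $H$ maps $S^\gamma$ to $S^{\gamma-1/4}$. Each variation of these operators with respect to $\chi$, in a direction from $S^{\gamma_1}$, adds $\gamma_1-3/2$ to the order of the result.
\item[(c)] If $g,e\in S^\gamma$, then the solution $(f,\mu)$ of \eqref{lin} at $\chi^q$ lies in $S^\gamma$.
\item[(d)] $\nu\in S^2$, $H\pa_q\chi^q\in S^0$ and $\Pi\pa_q\chi^q\in\varrho S^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first make two observations. Suppose that $|Z^jg|\le F$ for $j\le n$. Then
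\begin{equation}\label{ZK}
|Z^nKg|\lesssim\|F\|_{L^r},\quad\text{with an extra factor $\ep^{\sigma/2}$ if $Z^n$ contains an $x$ derivative.}
\end{equation}
Indeed, split the kernel into smooth dyadic pieces $K_d$ supported in $|y|\asymp d$. The norm of $\nabla^kK_d$ in the dual of $L^r$ is $O(d^{\sigma-k})$. At a point $x$, let $\pa_i$ fall on $g$ if $d\ll\ell_i(x)$, and on $K_d$ otherwise. In the first case $\ell_i$ is comparable to $\ell_i(x)$ on the domain of integration. So the piece contributes at most $Cd^\sigma\min(1,\ell_1/d)^i\min(1,\ell_2/d)^j\|F\|_{L^r}$, where $i,j$ count the derivatives $\pa_1,\pa_2$. Summation gives \eqref{ZK}.

Secondly, use $(x_1,c,q)$ with $c=\chi$ as coordinates on $U_0$, and $(\alpha,c,q)$ on the other bands. The derivatives $\ell_1\pa_1$, $\delta\pa_c$, $\delta\pa_q$ in these coordinates are
\[ \ell_1\pa_1-\frac{\ell_1\pa_1\chi}{\pa_2\chi}\pa_2,\qquad\frac\delta{\pa_2\chi}\pa_2,\qquad\delta\pa_q-\frac{\delta\pa_q\chi}{\pa_2\chi}\pa_2. \]
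We have $\ell_2\pa_2\chi\asymp\delta$, $\ell_1|\pa_1\chi|\lesssim\delta$ and $|\pa_q\chi|\lesssim1$. So these derivatives are bounded combinations of the $Z^1$, and conversely. Now $\pa_cA=\oint d\tau$ and $\pa_qA=-\oint\pa_q\chi\,d\tau$. These integrals, and those defining $\Pi$ and $H$, have the form $\int f\,dx_1/\pa_2\chi$ at fixed $(c,q)$. Applying $\delta\pa_c$ or $\delta\pa_q$ produces integrals of the same form, with factors $Z^jf$ and $Z^j\chi/\delta$. They are bounded by $P\lesssim\ep^{-1/4}$ times the size of these factors. Differentiating the endpoint in $H$ gives a factor $\ell_1/\pa_2\chi\lesssim\ep^{-1/4}$.

These observations show that (a) implies (b). A perturbation in $S^2$ preserves (a), and it preserves \eqref{class} with doubled constants. The operator $W\Pi$ maps $S^\gamma$ to $PS^\gamma$, and we apply \eqref{ZK}. A variation in the direction $\xi$ acts like $\delta\pa_q$, with $\xi$ in place of $\delta\pa_q\chi$.

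They also show that (a) implies (c). We bound $f$ and $\mu$ by \eqref{inv}, and then the $x$ derivatives of $f$ by absorption, using the small factor in \eqref{ZK}. Next, $\pa_q^kf$ solves \eqref{lin} with a right side containing fewer $q$ derivatives of $f$, and we argue by induction. Both implications remain valid if only $k$ derivatives in $q$ are controlled throughout.

We now prove (a), first for $x$ derivatives. Let $N_n$ be the supremum of $|Z^j\chi^q|/\delta$ over $x$ and over such derivatives with $1\le j\le n$. Then $N_1\asymp1$, and interpolation gives $N_j\lesssim N_n^{(j-1)/(n-1)}$. By the second observation and the chain rule, $Z^jR(\chi^q)$ is bounded by $\delta P$ times a sum of products $\prod N_{j_i}$ with $\sum(j_i-1)\le j-1$. So it is $O(\delta PN_n)$ for $1\le j\le n$. By \eqref{steady} and \eqref{ZK},
\[ \delta N_n\le C_n(1+\ep^{\sigma/2}\delta N_n). \]
Thus $N_n\lesssim1/\delta$ for small $\ep$, and for the remaining $\ep$ by compactness. Since $n$ is arbitrary, interpolation gives (a) without $q$ derivatives. Suppose (a) is known for derivatives of $\chi^q$ of order at most $k$ in $q$. Apply (c) to $\pa_q\chi^q$, which solves \eqref{lin} with $g=0$. This gives the order $k+1$.

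Finally, (d) follows from \eqref{interp}, Lemma~\ref{cubic}, \eqref{inv} and \eqref{flux}.
\end{proof}

\section{Construction}\label{con}

We first let $q$ move and correct $\chi^q$ to all orders. Call a function \emph{flat} if it belongs to every $S^\gamma$.

\begin{proposition}\label{approx}
There are $\chi\in\chi^q+S^2$ and a vector field $V(q)\in S^2$, defined for small $q\in\cS$, such that with
\[ \bar\theta=R(\chi),\qquad h_j=H\pa_{q_j}\chi,\qquad\psi=\chi+V_1h_1+V_2h_2, \]
the error $\mathcal E=K\bar\theta-\psi$ is flat. The equation $\dot q=V(q)$ has a solution that stays in $\cS$ for all large $t$, with $|q|\asymp t^{-1}$ and $|\dot q|\asymp t^{-2}$.
\end{proposition}

\begin{proof}
For $\chi=\chi^q+\xi$, let $\cN(\xi,V)=\chi-KR(\chi)+V\cdot H\pa_q\chi$. Then $\cN(0,0)=-\nu\cdot m\in S^2$. The derivative at $(0,0)$ is
\[ \cN'(\xi,V)=\xi-KW\Pi\xi+V\cdot h^0,\qquad h^0=H\pa_q\chi^q\in S^0. \]
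We claim that $\cN'$ has a right inverse that preserves every $S^\gamma$. Let $w_i=\pa_{q_i}R(\chi^q)$. Pairing \eqref{lin}, for $e=0$, with $w_i$ gives $\mu_i=\int gw_i$. By \eqref{dR}, the matrix $\int w_ih_j^0$ is skew. By \eqref{flux} and Proposition~\ref{family}, its entry $\int w_1h^0_2$ is $\Omega_*+o(1)$. Given $g\in S^\gamma$, we can therefore choose $V\in S^\gamma$ with $\int(g-V\cdot h^0)w_i=0$ for $i=1,2$. We then find $\xi$ from Lemma~\ref{symb}(c), with right side $g-V\cdot h^0$ and $e=0$. The multiplier vanishes, which proves the claim.

Suppose that two pairs $(\xi,V)$ in $S^2$ differ by an element of $S^\gamma$. By Lemma~\ref{symb}(b), the nonlinear parts of $KR$ differ by an element of $S^{\gamma+2-3/2}$. Those of $V\cdot H\pa_q\chi$ differ by an element of $S^{\gamma+2-3/2-1/4}$. So $\cN-\cN'$ gains $1/4$ of an order on differences. Successive corrections by the right inverse thus produce increments in $S^{2+n/4}$, $n=0,1,\dots$. We sum them asymptotically, cutting off the $n$th increment, $n\ge1$, to $|q|\le\ep_n$, where $\ep_n\to0$ fast enough. The resulting $\cN$ is flat. The first correction and Lemma~\ref{cubic} give, for small $q$,
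\[ V=\Omega_*^{-1}\nabla^\perp E_3+o(1)|q|^2. \]

Hence $\frac d{dt}|q|\asymp-|q|^2$ in $\cS$, and $V$ points strictly outward on both sides. On a small arc $|q|=\mathrm{const}$, the points whose trajectories leave through a given side form a nonempty open set. These two sets are disjoint. By connectedness, some trajectory never leaves.
\end{proof}

From now on everything is evaluated at $q=q(t)$, so that $\ep\asymp1/t$. By \eqref{transp}, $s$ and $\bar\theta$ are transported by $\nabla^\perp\psi$. Note also that $h_j-h_j^0\in S^{1/4}$.

The usual energy estimates allow perturbations of $\bar\theta$ to grow like $\exp(Ct^{5/4})$, which a flat error cannot compensate. We will obtain a polynomial bound from an adiabatic invariant. For a symmetric form $L$ we write $L(h)=L(h,h)$.

\begin{lemma}\label{adia}
Let $\omega$ be a skew form with trivial kernel on a real Hilbert space. Let $L(t)$ be a smooth family of inner products, each equivalent to the given one. Assume that
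\[ |\omega(h,g)|^2\le Ct^{1/2}L(h)L(g),\qquad|(\pa_t^kL)(h)|\le C_kt^{-k/3}L(h)\quad(k\ge1). \]
Then for large $t$ there are positive forms $\cA(t)\le Ct^{1/4}L(t)$, with $|\omega(h,g)|^2\le\cA(h)\cA(g)$, such that every $C^1$ solution of $\omega(\dot h,\cdot)=L(h,\cdot)+\omega(f,\cdot)$ satisfies
\[ \Big|\frac d{dt}\cA(h)\Big|\le Ct^{-2}\cA(h)+2\cA(h)^{1/2}\cA(f)^{1/2}. \]
\end{lemma}

\begin{proof}
Given an inner product $L$, write $\omega(h,g)=L(Bh,g)$, and take the polar decomposition $B=J|B|$. Then $J^2=-1$ and $L(h,Jh)=0$. Put
\[ \cA[L](h,g)=\omega(h,Jg)=L(|B|h,g). \]
If all forms are represented by operators in an arbitrary reference inner product, then
\[ \cA[L]=\frac2\pi\int_0^\infty B^*(y^2L+BL^{-1}B^*)^{-1}B\,dy. \]
This is clear for $L=1$, and both sides transform in the same way under a change of the reference product.

The formula makes sense for complex $L$ with $\|L-1\|\le1/4$, since the real part of $y^2L+BL^{-1}B^*$ is then at least $\frac23(y^2+BB^*)$. It follows that $|\cA[L](h,g)|^2\lesssim\cA[1](h)\cA[1](g)$. So $\cA[L]$ is a bounded analytic function of $L$, with values in forms on the completion of our space in the norm of $\cA[1]$. On that completion $\omega$ is represented by an orthogonal operator. Hence $J[L]$ is bounded and analytic there as well.

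For a family $L(t)$, define $\Sigma[L](h,g)=\frac12\dot\cA(h,Jg)$. This form is symmetric, since $\dot\cA(h,g)=\omega(h,\dot Jg)$ and $\dot JJ=-J\dot J$. Set
\[ L_0=L,\qquad\Sigma_n=\Sigma[L_n],\qquad L_{n+1}=L-\Sigma_n,\qquad\Sigma_{-1}=0. \]
At each time, use $L(t)$ as the reference product. Cauchy's estimates and the bound $\cA[L]\lesssim t^{1/4}L$ give, by induction,
\[ |\pa_t^k(\Sigma_n-\Sigma_{n-1})|\le C_{n,k}\,t^{-(k+1)/3-n/12}\,\cA[L]. \]
Now let $\cA$ and $J$ correspond to $L_n$. For large $t$, $\cA$ is comparable to $\cA[L]$. For a solution $h$ we have
\[ \cA(\dot h,h)=\omega(\dot h,Jh)=\Sigma_{n-1}(h,Jh)+\cA(f,h),\qquad\dot\cA(h,h)=-2\Sigma_n(h,Jh). \]
Therefore $\frac d{dt}\cA(h)=2(\Sigma_{n-1}-\Sigma_n)(h,Jh)+2\cA(f,h)$. Take $n=20$.
\end{proof}

We apply the lemma to perturbations of the form $w_h=\{\bar\theta,h\}$. For them, the linearized SQG equation with a source $w_f$ is
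\begin{equation}\label{linsqg}
\pa_th+\{\psi,h\}=Kw_h+f\qquad\text{on }\supp W,\text{ modulo functions of }(s,t).
\end{equation}
Let $\|h\|_t^2=\int w_h^2/W=\int W\{\chi,h\}^2$.

\begin{proposition}\label{poly}
There is $C$ such that, for large $t$ and all $T\ge t$, every smooth solution of \eqref{linsqg} with $h(T)=0$ satisfies
\[ \Big|\int w_h(t)\,g\,dx\Big|\le C\|g\|_t\int_t^T\tau^C\|f(\tau)\|_\tau\,d\tau\qquad\text{for all smooth }g. \]
\end{proposition}

\begin{proof}
\emph{Step 1: a moving frame.} With $\varrho=1$ on the old bands, let
\[ N=\frac{(\varrho^2\pa_1\chi,\ \pa_2\chi)}{\varrho^2(\pa_1\chi)^2+(\pa_2\chi)^2},\qquad v=-\zeta(s)(\Pi\pa_t\chi)N,\qquad\cD=\pa_t+v\cdot\nabla. \]
Since $N\cdot\nabla\chi=1$, we have $\cD s=0$ where $\zeta=1$. There $\nabla^\perp\psi-v$ is tangent to the level curves, and
\[ \nabla^\perp\psi=v+b\nabla^\perp\chi,\qquad b=N\cdot\nabla\psi. \]
By \eqref{P} and Lemma~\ref{symb}, $N_1\in\varrho^{-3}S^0$ and $N_2\in\varrho^{-4}S^0$. In particular $N_i\in\ell_iS^{-3/2}$. Since $\psi-\chi\in S^2$, we get $b\in1+S^{1/2}$.

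Passing from $\chi^q$ to $\chi$ changes $\Pi\pa_q\chi$ by an element of $S^{1/2}\subset\varrho S^0$. So $\Pi\pa_t\chi\in\varrho S^2$, and $v\in\varrho^{-3}S^2=\ell_1S^{1/2}$. It follows that $\cD=V\cdot\pa_q+v\cdot\nabla$ raises the order by $1/2$. Consequently, for $k\ge1$,
\begin{equation}\label{slow}
|\nabla\cD^{k-1}v|+|\cD^{k-1}\dv v|+|\cD^k\log(b/P)|+|\cD^kh_j|\le C_kt^{-k/3}.
\end{equation}

\emph{Step 2: the Hamiltonian form.} We identify functions at different times by the flow of $v$. The measure $w_h\,dx=d\bar\theta\wedge dh$ is then transported, so the skew form $\omega(h,g)=\int w_hg\,dx$ does not depend on time. Equation \eqref{linsqg} becomes
\begin{equation}\label{ham}
\omega(\cD h,g)=Q_t(h,g)+\omega(f,g),\qquad Q_t(h,g)=\int\frac bWw_hw_g-\int w_hKw_g.
\end{equation}
Our Hilbert space is the completion of the smooth even functions in $\|\cdot\|_t$, modulo null elements. On it $\omega$ has trivial kernel. Put
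\[ L(h)=Q_t(h)+\omega(h,h_1)^2+\omega(h,h_2)^2. \]

We claim that $L(h)\asymp\|h\|_t^2$. Consider first the background. There $\pa_q\nu=0$, so the functions $\pa_{q_j}\theta$ lie in the kernel of $Q$. By \eqref{Q}, $Q$ is coercive on a complement of their span. Since $\Omega_*\ne0$, the two added squares make it coercive on the whole space. Now return to $\bar\theta$. On the old bands, $\chi$ and $h_j$ are $o(1)$ close to their background values, in $C^1$ and $C^0$ respectively. For the new bands we use that the $h_j$ are bounded, that $\|W_0\|_{L^2}\lesssim a$, and that
\begin{equation}\label{hls}
\iint\frac{|w(x)w'(y)|}{|x-y|}\,dx\,dy\lesssim\|w\|_{L^{4/3}}\|w'\|_{L^{4/3}},\qquad\|w\|_{L^{4/3}}^2\le\|W\|_{L^2}\int\frac{w^2}W.
\end{equation}
The second inequality holds on each band separately. So all nonlocal terms of $L$ that involve the new bands are $O(\sqrt a)\|h\|_t^2$. This proves the claim. It is the last restriction on $a$, which we now fix.

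Poincar\'e's inequality on each level curve gives
\[ |\omega(h,g)|\le(\max P)\|h\|_t\|g\|_t\lesssim t^{1/4}\|h\|_t\|g\|_t. \]
A time derivative of the local part of $L$ multiplies its integrand by $\cD\log(b/P)-\dv v$. By \eqref{slow}, the $k$th derivative of $K(x-y)$ along the flow of $v$ is $O(t^{-k/3}/|x-y|)$. The $k$th derivative of $\omega(h,h_j)$ for fixed $h$ is $\int w_h\cD^kh_j$. Hence \eqref{slow} and \eqref{hls} give $|\pa_t^kL|\le C_kt^{-k/3}L$, and Lemma~\ref{adia} applies.

Let $Y_j=\omega(h,h_j)$ and $X=\cA(h)^{1/2}$. Replacing $Q_t$ by $L$ in \eqref{ham} replaces $f$ by $f+\sum Y_jh_j$. Since $\|h_j\|_t\lesssim1$, we obtain
\begin{equation}\label{X}
X(t)\lesssim\int_t^T\tau\big(\|f\|_\tau+|Y|\big)\,d\tau.
\end{equation}

\emph{Step 3: the two slow directions.} Differentiate the identity $V\cdot\pa_q\bar\theta+\{K\bar\theta-\mathcal E,\bar\theta\}=0$ in $q_j$. We find that $h_j$ solves \eqref{linsqg} with source $-\sum_k(\pa_{q_j}V_k)h_k-\pa_{q_j}\mathcal E$. Since $Q_t$ is symmetric, \eqref{ham} gives
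\begin{equation}\label{Y}
\dot Y_j=-\sum_k(\pa_{q_j}V_k)Y_k+\omega(f,h_j)-\omega(h,\pa_{q_j}\mathcal E).
\end{equation}
In the same way, $\Omega=\omega(h_1,h_2)$ satisfies $\dot\Omega=-(\dv_qV)\Omega+O(t^{-\infty})$. Since $\Omega=\Omega_*+o(1)$, the integral $\int^t\dv_qV\,d\tau$ stays bounded.

The homogeneous part of \eqref{Y} is adjoint to the system $\dot z=(\pa_qV)z$. This system has bounded coefficients, its Wronskian is bounded above and below, and it has the solution $V(q(t))$, of size $t^{-2}$. By reduction of order, its fundamental matrix and the inverse grow at most polynomially. Therefore
\[ |Y(t)|\lesssim\int_t^T\big(\tau^C\|f\|_\tau+\tau^{-4}X\big)\,d\tau. \]
We insert this into \eqref{X} and apply Gronwall's inequality. This gives $X(t)\lesssim\int_t^T\tau^C\|f\|_\tau\,d\tau$. Finally, $|\omega(h,g)|\le X\cA(g)^{1/2}\lesssim t^{1/8}X\|g\|_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
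On the part of each band where $\zeta=1$, let $\varphi\in\R/\Z$ be the travel time along $\nabla^\perp\chi$ from $\alpha=\pi$, divided by $P$. Then $\{s,\varphi\}=1$. The flow of $\nabla^\perp\psi$ preserves both $s$ and area, so it shifts $\varphi$ by a function of $(s,t)$. After we subtract this shift, $(s,\varphi)$ are Lagrangian coordinates for this flow. By Lemma~\ref{symb}, each derivative of the coordinate map and of its inverse grows at most polynomially in $t$. All Sobolev norms below are taken in these coordinates.

We look for a solution obtained from $\bar\theta$ by replacing $G(s)$ with $G(s+\eta)$ on each band. Let $\zeta_1(s)$ be a cutoff that equals one near $\supp G'$ and is supported in the interior of $\{\zeta=1\}$. Consider the problem
\begin{equation}\label{eta}
\pa_t\eta+\{\Phi,s+\eta\}=0,\qquad\Phi=\zeta_1\big(K[G(s+\eta)-G(s)]+\mathcal E\big),\qquad\eta(T)=0.
\end{equation}
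As long as $\eta$ is uniformly small, $\zeta_1=1$ near the support of $G'(s+\eta)$, and we get an exact solution of \eqref{sqg}. Like \eqref{sqg}, the problem \eqref{eta} is locally well posed for smooth data, and the solution continues while it is small in $H^3$. We write it as
\begin{equation}\label{eta2}
\pa_t\eta=\zeta_1\pa_\varphi K(G'\eta)+F,\qquad\|F\|_{L^2}\lesssim t^C\|\eta\|_{H^3}^2+O(t^{-\infty}).
\end{equation}

The mean $\bar\eta$ of $\eta$ in $\varphi$ satisfies $\pa_t\bar\eta=\bar F$. Write $\eta-\bar\eta=\pa_\varphi h$. Then $w_h=G'(\eta-\bar\eta)$, and $h$ solves \eqref{linsqg} with $f=K(G'\bar\eta)+\pa_\varphi^{-1}(F-\bar F)$. Since $\|g\|_t\lesssim\|\pa_\varphi g\|_{L^2}$, Proposition~\ref{poly} bounds $G'\eta$ in $H^{-1}$. Integrating \eqref{eta2} then gives
\begin{equation}\label{low}
\|\eta(t)\|_{H^{-1}}\lesssim\int_t^T\tau^C\|F(\tau)\|_{L^2}\,d\tau.
\end{equation}

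The linear operator in \eqref{eta2} is pseudodifferential of order zero, with polynomially growing seminorms. Its principal symbol is purely imaginary, so its symmetric part has order $-1$. For the nonlinear terms we use the standard product and commutator estimates. For $k\ge0$, while $\eta$ is small in $H^3$, we get
\begin{equation}\label{high}
\Big|\frac d{dt}\|\eta\|_{H^k}\Big|\le C_kt^{C_k}\big(\|\eta\|_{H^{k-1}}+\|\eta\|_{H^3}\|\eta\|_{H^k}\big)+O(t^{-\infty})\big(1+\|\eta\|_{H^k}\big).
\end{equation}

Suppose that $\|\eta(\tau)\|_{H^3}\le\tau^{-n}$ on $[t,T]$, with $n$ large. Use \eqref{low}, and then \eqref{high} for $k=0,1,2,3$ in turn. We obtain $\|\eta(t)\|_{H^3}\le C_nt^{C_*-2n}$, where $C_*$ does not depend on $n$. Fix $n>C_*+1$. By continuity, the assumed bound holds on an interval $[t_0,T]$, with $t_0$ independent of $T$. Repeating the estimate improves the exponent indefinitely. Induction on $k$ in \eqref{high} then gives $\|\eta(t)\|_{H^k}\le C_{k,n}t^{-n}$ for all $k$ and $n$, uniformly in $T$. Letting $T\to\infty$ along a subsequence, we obtain a smooth solution $\theta$ of \eqref{sqg} on $[t_0,\infty)$ with
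\[ \|\theta(\cdot,t)-\bar\theta(\cdot,t)\|_{C^k(\T_M)}=O(t^{-n})\qquad\text{for all }k,n. \]

It remains to examine $\bar\theta$. We have $|\nabla\bar\theta|=W|\nabla\chi|\lesssim\delta^{-1/6}$, and $\delta\asymp t^{-3/2}$. Let $(\pi,y(t))$ be the point where the level curve through $p$ crosses the line $x_1=\pi$. By \eqref{P}, on a segment of fixed length around this point,
\[ \pa_2\bar\theta(\pi,x_2,t)=aG_0'(s)P\,\pa_2\chi\asymp\big(|x_2-y(t)|+\delta\big)^{-1/6}. \]
This gives the gradient bounds in \eqref{rate}. Next, take the finite difference of order $k-1$ of $\pa_2\bar\theta$, starting at $y(t)$, with step a large multiple of $\delta$. Its first term dominates, so $\|\pa_2^k\bar\theta\|_{L^\infty}\gtrsim\delta^{5/6-k}\asymp t^{(6k-5)/4}$.

By \eqref{P}, the functions $\bar\theta$ are bounded in $C^{5/6}$. They converge to $R(\chi^0)$, and so the convergence is uniform. The limit is steady because $\nu(0)=0$, which means that $KR(\chi^0)=\chi^0$. The last display with $\delta=0$ shows that it is no better than $C^{5/6}$. Shifting time and rescaling from $\T_M$ to $\T^2$ completes the proof.
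\end{proof}

\begin{thebibliography}{99}

\bibitem{ADDMW} W.~Ao, J.~D\'avila, M.~del Pino, M.~Musso and J.~Wei, \textit{Travelling and rotating solutions to the generalized inviscid surface quasi-geostrophic equation}, Trans. Amer. Math. Soc. \textbf{374} (2021).

\bibitem{AK} V.~Arnold and B.~Khesin, \textit{Topological Methods in Hydrodynamics}, Springer, 1998.

\bibitem{BN} A.~Boutet de Monvel and G.~Nenciu, \textit{On the theory of adiabatic invariants for linear Hamiltonian systems}, C. R. Acad. Sci. Paris \textbf{310} (1990), 807--810.

\bibitem{CCG} A.~Castro, D.~C\'ordoba and J.~G\'omez-Serrano, \textit{Global smooth solutions for the inviscid SQG equation}, Mem. Amer. Math. Soc. \textbf{266} (2020).

\bibitem{CFMS} A.~Castro, D.~Faraco, F.~Mengual and M.~Solera, \textit{Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation}, arXiv:2502.10274.

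\bibitem{CZ} X.~Chen and Z.~Zhang, \textit{Double exponential growth for the Euler equation on the whole plane}, arXiv:2611.11705.

\bibitem{CS} A.~Choffrut and V.~\v Sver\'ak, \textit{Local structure of the set of steady-state solutions to the 2D incompressible Euler equations}, Geom. Funct. Anal. \textbf{22} (2012), 136--201.

\bibitem{CMT} P.~Constantin, A.~Majda and E.~Tabak, \textit{Formation of strong fronts in the 2D quasi-geostrophic thermal active scalar}, Nonlinearity \textbf{7} (1994), 1495--1533.

\bibitem{Cord} D.~C\'ordoba, \textit{Nonexistence of simple hyperbolic blow-up for the quasi-geostrophic equation}, Ann. of Math. \textbf{148} (1998), 1135--1152.

\bibitem{CDLM} D.~C\'ordoba, \'O.~Dom\'inguez, J.~Lucas-Manch\'on and L.~Mart\'inez-Zoroa, \textit{Blow-up at finite time for the generalized SQG equations in the Sobolev well-posedness regime}, arXiv:2608.17192.

\bibitem{CF} D.~C\'ordoba and C.~Fefferman, \textit{Growth of solutions for QG and 2D Euler equations}, J. Amer. Math. Soc. \textbf{15} (2002), 665--670.

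\bibitem{Den} S.~Denisov, \textit{Infinite superlinear growth of the gradient for the two-dimensional Euler equation}, Discrete Contin. Dyn. Syst. \textbf{23} (2009), 755--764.

\bibitem{GS} P.~Gravejat and D.~Smets, \textit{Smooth travelling-wave solutions to the inviscid surface quasi-geostrophic equation}, Int. Math. Res. Not. (2019).

\bibitem{HK} S.~He and A.~Kiselev, \textit{Small scale creation for solutions of the SQG equation}, Duke Math. J. \textbf{170} (2021), 1027--1041.

\bibitem{Held} I.~Held, R.~Pierrehumbert, S.~Garner and K.~Swanson, \textit{Surface quasi-geostrophic dynamics}, J. Fluid Mech. \textbf{282} (1995), 1--20.

\bibitem{KN} A.~Kiselev and F.~Nazarov, \textit{A simple energy pump for the periodic 2D surface quasi-geostrophic equation}, Abel Symp. \textbf{7}, Springer, 2012, 175--179.

\bibitem{KRYZ} A.~Kiselev, L.~Ryzhik, Y.~Yao and A.~Zlato\v s, \textit{Finite time singularity for the modified SQG patch equation}, Ann. of Math. \textbf{184} (2016), 909--948.

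\bibitem{KS} A.~Kiselev and V.~\v Sver\'ak, \textit{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. \textbf{180} (2014), 1205--1220.

\bibitem{Mar} Y.~Martel, \textit{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations}, Amer. J. Math. \textbf{127} (2005), 1103--1140.

\bibitem{Nen} G.~Nenciu, \textit{Linear adiabatic theory. Exponential estimates}, Comm. Math. Phys. \textbf{152} (1993), 479--496.

\bibitem{VW} J.~Vanneste and D.~Wirosoetisno, \textit{Two-dimensional Euler flows in slowly deforming domains}, Phys. D \textbf{237} (2008), 774--799.

\bibitem{Zla} A.~Zlato\v s, \textit{Exponential growth of the vorticity gradient for the Euler equation on the torus}, Adv. Math. \textbf{268} (2015), 396--403.

\bibitem{Zla2} A.~Zlato\v s, \textit{Local regularity and finite time singularity for the generalized SQG equation on the half-plane}, arXiv:2305.02427.

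\end{thebibliography}
\end{document}
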